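# ON NODAL SURFACES OF NEUMANN EIGENFUNCTIONS IN CONVEX DOMAINS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the nodal surface of the second Neumann eigenfunction of a smooth, centrally symmetric convex domain in $\mathbf R^3$ can have arbitrarily large genus. This disproves Jerison's Lipschitz graph conjecture for nodal sets in every dimension $n\ge3$. In high dimensions the nodal set can be $\varepsilon$-dense in a convex domain which is $\varepsilon$-close to a ball.

## 1. Introduction

The "hot spots" conjecture of J. Rauch predicts that a second Neumann eigenfunction takes its extreme values on the boundary. In the plane it was proved for various classes of domains by Bañuelos and Burdzy (1999), Jerison and Nadirashvili (2000), Atar and Burdzy (2004) and Judge and Mondal (2020). A preprint of OpenAI (2026) treats all smooth simply connected planar domains. In higher dimensions, de Dios Pont (2024) found convex counterexamples in $\mathbf R^n$ for large $n$, and Atar and Burdzy (2026) found a starlike one in $\mathbf R^3$. To our knowledge, the problem is open for convex domains in $\mathbf R^3$.

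One approach to the conjecture is to understand the nodal set first. Burdzy (2002) proposed it for planar domains without a line of symmetry, and Jerison (2019) developed a program of this kind in all dimensions. Call a domain $D$ *symmetric* if $D=-D$. The program rests on Conjecture 2.2 of Jerison (2019), which says that in a symmetric convex domain $D\subset\mathbf R^n$, every second Neumann eigenfunction $u$ satisfies
$$\{x\in D:u(x)=0\}=\{(x',x_n)\in D:x_n=\psi(x')\}\tag{1}$$
in suitable coordinates, where $\psi$ has a Lipschitz constant depending only on $n$. The examples of de Dios Pont do not contradict this, since their nodal sets are flat.

The evidence that nodal sets are simple comes mostly from the plane.

(a) In a simply connected domain the nodal line is a simple arc, by Courant's theorem and an inequality of Pólya (1952). Freitas and Leylekian (2026) showed that it may be closed if there is a hole.

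(b) The eigenfunction is monotone in some direction in convex domains with two axes of symmetry and in lip domains; see Jerison and Nadirashvili (2000) and Atar and Burdzy (2004).

(c) The position of the nodal line can be estimated in long convex domains and in triangles; see Jerison (2000), Burdzy (2002) and Chen, Gui and Yao (2023).

We will show that symmetric convex domains in higher dimensions behave very differently.

(d) In $\mathbf R^3$ the nodal surface can have arbitrarily large genus, and the two nodal domains can be linked infinitely many times. For every $n\ge3$, (1) can fail even if $\psi$ is only required to be continuous (Theorem 1).

(e) For large $n$, the nodal set can come within distance $\varepsilon$ of every point of a domain which is $\varepsilon$-close to the unit ball (Theorem 2). So there is no dimension-free estimate of its position, even for such domains.

These results do not decide the hot spots conjecture in $\mathbf R^3$, but they rule out proving it by way of (1).

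The proof of (d) starts with a hexagonal prism and repeatedly truncates it near one point. It uses a uniform version of the classical expansion of solutions at a corner, for which see Grisvard (1985). The proof of (e) borrows two ideas from de Dios Pont (2024): a convex potential can be simulated by a convex body of high dimension, and a steep potential transports values of the eigenfunction along its flow lines.

We also mention that Enciso and Peralta-Salas (2015) produced nodal sets of prescribed topology on closed manifolds by choosing the Riemannian metric. Here the metric is flat and only the convex boundary may be varied.

## 2. Truncated edges and nodal surfaces

All domains whose eigenvalues we consider are bounded. The Neumann eigenvalues are $0=\mu_1<\mu_2\le\dots$, and a second eigenfunction has exactly two nodal domains. We write $\operatorname{lk}$ for the linking number of two disjoint closed curves in $\mathbf R^3$.

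**Theorem 1.** *(i) For every $m$ there is a symmetric convex domain in $\mathbf R^3$ with $C^\infty$ boundary for which $\mu_2$ is simple and the nodal set is a smooth surface with boundary, of genus at least $m$.*

*(ii) There exist a symmetric convex domain in $\mathbf R^3$, a second eigenfunction $u$, and closed curves $\Lambda_k^+\subset\{u>0\}$, $\Lambda_k^-\subset\{u<0\}$, $k\ge1$, such that $\operatorname{lk}(\Lambda_j^+,\Lambda_k^-)=\delta_{jk}$ for all $j,k$.*

*(iii) For every $n\ge3$ there is a symmetric convex domain in $\mathbf R^n$ for which $\mu_2$ is simple and (1) fails for all coordinate systems and all continuous $\psi$.*

We will use two standard facts. Suppose that convex domains $D_i$ converge to a convex domain $D$ in the Hausdorff metric, so that they are uniformly Lipschitz.

**(C)** The eigenvalues converge. Normalized eigenfunctions $u_i$ of a fixed index are uniformly Hölder continuous, and a subsequence converges uniformly to an eigenfunction of $D$.

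**(T)** Suppose also that, in a fixed ball, $D_i$ coincides with a cylinder parallel to a unit vector $e_i\to e$. Then for each $k$ the derivatives $\partial_{e_i}^ku_i$ are bounded in $H^1$ and in $C^\sigma$ in a smaller ball, where $\sigma\in(0,1)$ does not depend on $i$. In particular, they converge uniformly there when $u_i$ does.

Fact (T) holds because difference quotients in the direction $e_i$ satisfy the same equation and boundary condition as $u_i$, so the estimates of Caccioppoli and De Giorgi apply to them.

The first two lemmas concern the truncated wedge
$$W=W(\theta,r)=\{p=(\xi,\nu):\nu>(|\xi|-r)_+\tan\theta\},\qquad 0<\theta<\pi/2,\quad r>0.$$
Put $\beta=\theta/\pi$. The Schwarz–Christoffel map
$$F(\zeta)=\int_0^\zeta(\rho^2-t^2)^{-\beta}\,dt$$
takes the upper half-plane onto $W$, if $\rho>0$ is chosen so that $F(\rho)=r$. Note that $r$ is comparable to $\rho^{1-2\beta}$ and that $F'(0)=\rho^{-2\beta}$.

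**Lemma 1.** *There is a function $\varphi=\varphi_{\theta,r}$, even in $\xi$, which solves $\Delta\varphi=1$ in $W$ with the Neumann condition and has the following properties.*

*(a) $\varphi(0)=0$, and $\varphi>0$ on the rest of $\partial W$.*

*(b) $\varphi_{\xi\xi}(0)>0$ and $\varphi_{\nu\nu}(0)\ge1/2$.*

*(c) $\varphi_{\theta,r}(p)=r^2\varphi_{\theta,1}(p/r)$. The function $\varphi_{\theta,1}$ depends continuously on $\theta$, and for each $\theta$ it equals $|p|^2/4+O(1+|p|)$.*

**Proof.** Let $d=r\tan\theta$, $Y=\nu+d$ and $v_0=d\,\xi/Y$. Then $v_0=\xi$ on the flat part of $\partial W$, and $v_0=\pm r$ on the two rays. Let $v$ be the bounded harmonic function with these boundary values, and put $w=v-v_0$. In $W\cap\{\xi>0\}$ the function $w$ is bounded and strictly superharmonic, with zero boundary values. Hence it is positive there. Define $\varphi$ by $\varphi(0)=0$ and
$$2\nabla\varphi=(\xi,Y)+d\,(v_\nu,-v_\xi)=\Big(1-\frac{d^2}{Y^2}\Big)(\xi,Y)+d\,(w_\nu,-w_\xi).$$
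The first expression has curl $0$ and divergence $2$. Both terms of the second are tangent to $\partial W$. They point away from the origin along $\partial W$, the last one strictly by Hopf's lemma. This gives the Neumann condition and (a).

A positive superharmonic function in a quarter disc is at least $c\,\xi\nu$ near the corner. Thus $\varphi_{\xi\xi}(0)=d\,w_{\xi\nu}(0)/2>0$. By the maximum principle $v\le\xi$ for $\xi\ge0$, with equality on both axes near $0$. Thus $v_{\xi\nu}(0)\le0$, and so $\varphi_{\nu\nu}(0)\ge1/2$.

The scaling in (c) is clear. The function $v\circ F$ is the Poisson integral of Hölder continuous data which depend continuously on $\theta$ and are constant near $\pm\infty$. So the conjugate of $v$ depends continuously on $\theta$ and grows logarithmically, which gives the rest of (c). $\square$

**Lemma 2.** *Let $\beta\le\beta_0<1/2$ and $0<\sigma<1$, and suppose that $\gamma=(2+\sigma)(1-2\beta)$ is not an integer. Suppose that $u\in H^1(W\cap B(0,R))$ satisfies the Neumann condition on $\partial W$, and that for some constant $a$,*
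$$|\Delta u(p)-a|\le M|p|^\sigma,\qquad |u-a\varphi|\le M.$$
*Then*
$$(u-a\varphi)(F(\zeta))=\sum_{0\le j<\gamma}c_j\operatorname{Re}\zeta^j+O(|\zeta|^\gamma),\qquad|\zeta|\le R_1.\tag{2}$$
*The radius $R_1$ and the bounds on the $c_j$ and on the remainder depend only on $M$, $R$, $\beta_0$ and the distance from $\gamma$ to the integers. In particular, they do not depend on $r$.*

**Proof.** Fix $q>1$ with $2\beta_0q<1$. From $|F'(\zeta)|\le\max_\pm|\zeta\pm\rho|^{-2\beta}$ we obtain $|F(\zeta)|\le C|\zeta|^{1-2\beta}$. We also see that the $L^q$ average of $|F'|^2$ over $\{|\zeta|<t\}$ is at most $Ct^{-4\beta}$.

Extend $(u-a\varphi)\circ F$ evenly to a disc of fixed radius, and let $\Gamma$ be its Laplacian. By the Neumann condition, $\Gamma$ has no part concentrated on the real axis. Its $L^q$ average over $\{|\zeta|<t\}$ is therefore at most $Ct^{\gamma-2}$. Consider the integral over the disc
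$$\frac1{2\pi}\int\Big(\log\Big|1-\frac\zeta\omega\Big|+\sum_{1\le j<\gamma}\frac1j\operatorname{Re}\frac{\zeta^j}{\omega^j}\Big)\Gamma(\omega)\,dA(\omega).$$
Its Laplacian is $\Gamma$. Applying Hölder's inequality on dyadic annuli, separately for $|\omega|\le2|\zeta|$ and $|\omega|>2|\zeta|$, shows that it is $O(|\zeta|^\gamma)$. After subtracting it we are left with a bounded even harmonic function, whose Taylor expansion gives (2). $\square$

We now describe the domains. Let $N_1=(0,1)$, and let $N_2,N_3$ be its rotations by $\pm2\pi/3$. Let $Q$ be the regular hexagon $\{|N_j\cdot(x,y)|<1,\ j=1,2,3\}$, and put $\lambda=\mu_2(Q)$.

The nodal line of a second eigenfunction of $Q$ is a simple arc. A symmetric arc passes through $0$, and the symmetry exchanges its sides, so no second eigenfunction is even. Hence all of them are odd, and their gradients at $0$ do not vanish. It follows that the eigenspace is isomorphic to $\mathbf R^2$ as a representation of the symmetry group of $Q$. Let $U$ be an element of it which is even in $x$, odd in $y$, and positive for $y>0$.

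By Theorem 1.1 of Jerison and Nadirashvili (2000), in a convex domain symmetric in both axes, the lowest eigenfunction which is odd in $y$ satisfies $U_x\le0$ for $x,y>0$, with this choice of sign. Because of the slanted sides of $Q$, $U_x\not\equiv0$. Reflecting across $y=1$ and applying Hopf's lemma to $U_x$ on $x=0$, we get
$$U_{xx}(0,1)<0.\tag{3}$$

Let $h_0=\pi/(2\sqrt\lambda)$ and $\Pi=Q\times(-h_0,h_0)$. The second eigenspace of the prism $\Pi$ is spanned by that of $Q$ and by $\sin(\sqrt\lambda z)$. Let $G$ be the group generated by $-I$, the reflection $x\mapsto-x$, and the rotation by $2\pi/3$ about the $z$-axis. Let $\mathcal U$ be a small open neighborhood of $\Pi$ in the class of $G$-invariant convex domains.

For $D\in\mathcal U$, let $E(D)$ be the span of the eigenfunctions of $\mu_2,\mu_3,\mu_4$. By (C), it is isomorphic to $\mathbf R^2\oplus\mathbf R$ as a representation of $G$. The two summands are irreducible and inequivalent, so they consist of eigenfunctions, with eigenvalues $\mu'$ and $\mu''$, say. Let $f$ and $g$ be their normalized elements which are even in $x$ and close to positive multiples of $U$ and $\sin(\sqrt\lambda z)$. All these objects depend continuously on $D$. We call $D$ *balanced* if $\mu'=\mu''$. In that case every nonzero element of $E(D)$ is a second eigenfunction.

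Let $T_h(x,y,z)=(x,y,hz)$. The derivative of $(\mu'-\mu'')(T_hD)$ at $h=1$ is $2\int_D(g_z^2-f_z^2)$, which is positive if $\mathcal U$ is small. This has the following consequence.

**(B)** If $D$ is balanced, then $(\mu'-\mu'')(T_hD)$ has the sign of $h-1$ for $h$ near $1$. Hence, if domains $D_i(h)\in\mathcal U$ are continuous in $h$ and converge to $T_hD$, then $D_i(h_i)$ is balanced for large $i$ and suitable $h_i\to1$.

Suppose that $D\in\mathcal U$ is a balanced polytope. Let $P$ be a point of the plane $x=0$ with $g(P)>0$, lying in the interior of a face which is neither horizontal nor vertical. Near $P$ we use orthonormal coordinates $(x,s,\nu)$ centered at $P$, where the $s$-axis lies in the face and the $\nu$-axis points into $D$. We call $(D,u,P)$ a *saddle* if $u=f-bg$ for some $b$ and, at $P$,
$$u=0,\qquad\nabla u=0,\qquad u_{xx}<0<u_{ss},\qquad u_{\nu\nu}\ne0.$$
Since $u$ is even in $x$ and extends evenly in $\nu$, we always have $u_x(P)=u_\nu(P)=0$, and the Hessian at $P$ is diagonal.

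**Lemma 3.** *There exists a saddle with $u_{\nu\nu}(P)>0$.*

**Proof.** The polytope
$$\{|z|<h_0,\ |N_j\cdot(x,y)-\delta z|<1,\ j=1,2,3\}$$
is $G$-invariant. For small $\delta>0$, use (B) to stretch it to a balanced polytope $D'$. The edge of $D'$ near $\{y=1,z=h_0\}$ is parallel to the $x$-axis, and its dihedral angle is acute. Let $P'$ be its midpoint and let $b'=(f/g)(P')$. By (3) and (T), we can fix $\delta$ so that
$$a:=-(f-b'g)_{xx}(P')>0.$$

Cut off the corresponding edge of $T_hD'$ by a plane making equal angles with the two faces, so that the new face has width $2r$. Make the same cut at all $G$-images of the edge. By (B) we obtain balanced polytopes $D_i$ with $r_i\to0$ and $h_i\to1$. Near $P'$, the domain $D_i$ is a cylinder over $W(\theta_i,r_i)$, and $\theta_i\to\theta\in(\pi/4,\pi/2)$ because the angle was acute.

Let $u_i=f-b_ig$ on $D_i$, for any sequence $b_i\to b'$, and restrict it to the plane $x=0$. The two-dimensional Laplacian of the restriction is $-\partial_x^2u_i-\mu_2u_i$. By (T), this is bounded in $C^\sigma$ and its value at the origin of $W$ tends to $a$. Since $\theta>\pi/4$, we can decrease $\sigma$ so that $\gamma$ stays below $1$ in Lemma 2. The remainder in (2) is then $O(r_i^{2+\sigma})$ within distance $r_i$ of the origin. Therefore
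$$r_i^{-2}\big(u_i(r_ip)-u_i(0)\big)\to a\,\varphi_{\theta,1}(p)\tag{4}$$
uniformly on the unit half-disc. By reflection and Schauder estimates, the convergence is in $C^2$ near $0$.

First take $b_i$ to be the value of $f/g$ at the origin of $W$. We have $f/g-b_i=u_i/g$. So (4) and Lemma 1(a) show that the restriction of $f/g$ to the flat part of $\partial W$ has a local minimum at a point $P_i$ at distance $o(r_i)$ from the origin.

Now take $b_i=(f/g)(P_i)$. Then $u_i$ and $\nabla u_i$ vanish at $P_i$. For large $i$, (4) and Lemma 1(b) give $\partial_s^2u_i(P_i)>0$ and $\partial_\nu^2u_i(P_i)>0$, while $\partial_x^2u_i(P_i)\to-a$. $\square$

The next lemma is the main step. It reverses the sign of $u_{\nu\nu}$ without disturbing the signs of $u$ along the two axes in the face.

**Lemma 4.** *Let $(D,u,P)$ be a saddle. There exist $R_0>0$, saddles $(D_i,u_i,P_i)$ with the opposite sign of $u_{\nu\nu}$, and orientation preserving homeomorphisms $\Phi_i$ of $\mathbf R^3$ with $\Phi_i(D)=D_i$ and $\Phi_i(P)=P_i$, such that the following hold.*

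*(a) $\Phi_i\to\mathrm{id}$ and $u_i\circ\Phi_i\to u$ uniformly on $\overline D$.*

*(b) $\Phi_i$ maps the $(x,\nu)$- and $(s,\nu)$-planes at $P$ onto the corresponding planes at $P_i$.*

*(c) At distances in $(0,R_0]$ from $P$, the function $u_i\circ\Phi_i$ is negative on the $x$-axis and positive on the $s$-axis.*

**Proof.** Let $e$ be the one of the coordinates $x,s$ for which $u_{ee}(P)$ has the same sign as $u_{\nu\nu}(P)$, and let $\xi$ be the other.

For $(h,t)$ near $(1,0)$, let $P(h,t)$ be the image under $T_h$ of the point $s=t$ of the $s$-axis. Use the orthonormal coordinates of the face of $T_hD$ centered at $P(h,t)$. Let $D(h,t)$ be the intersection of $T_hD$ with all $G$-images of the convex set
$$\{\nu>(|\xi|-r)\tan\theta\}.$$
This set is invariant under $x\mapsto-x$, which is the only nontrivial element of $G$ preserving the face. So for small $\theta$ and $r$, in a fixed neighborhood of $P$, the domain $D(h,t)$ is a cylinder over $W(\theta,r)$ parallel to the $e$-axis. By Lemma 1(c), we can choose $r=r(\theta)$ so small that, as $\theta\to0$,
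$$\rho^\beta\to0,\qquad\varphi_{\theta,r}(p)-|p|^2/4\to0\quad\text{locally uniformly}.$$
Then $D(h,t)\to T_hD$, and $F$ tends to the identity. Let $u_{h,t}=f-bg$ on $D(h,t)$, with $b$ chosen so that $u_{h,t}$ vanishes at $P(h,t)$.

By (T), Lemma 2 applies to the restriction of $u_{h,t}$ to the plane $e=0$, with $a$ equal to its two-dimensional Laplacian at the origin. The constants are uniform, since $\gamma\to2+\sigma$. Thus
$$u_{h,t}\circ F=a\,\varphi\circ F+c_1\operatorname{Re}\zeta+c_2\operatorname{Re}\zeta^2+O(|\zeta|^{2+\sigma/2}).\tag{5}$$
Suppose that $\theta\to0$ and that $(h,t)$ converges. Then $u_{h,t}$ converges uniformly to the corresponding function $v$ on the uncut domain, which is smooth near the origin. The remainder in (5) is uniform, so we may compare (5) with the Taylor expansion of $v$. We obtain
$$c_1\to v_\xi(0),\qquad c_2\to\tfrac14\big(v_{\xi\xi}(0)-v_{\nu\nu}(0)\big).\tag{6}$$

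We next choose $h$ and $t$. For fixed $\theta$, the two functions
$$(\mu'-\mu'')(D(h,t)),\qquad\partial_su_{h,t}(P(h,t))\tag{7}$$
are continuous in $(h,t)$. On the uncut domain with $h=1$, the second one equals $g\,\partial_s(u/g)$, and it has the sign of $t$ for small $t$. Given a small $\eta>0$, choose $\eta'\in(0,\eta)$ so that these signs persist on the uncut domains for $t=\pm\eta$ and $|h-1|\le\eta'$.

They also persist on the cut domains if $\theta$ is small. When $e=s$, this follows from (T). When $\xi=s$, it follows from (6), because the derivative in question is $c_1\rho^{2\beta}$. By (B), the first function in (7) has opposite signs for $h=1\pm\eta'$ when $\theta$ is small. The Poincaré–Miranda theorem now gives a common zero of the two functions in the rectangle.

Letting $\eta\to0$ and $\theta\to0$, we obtain balanced polytopes $D_i\to D$, second eigenfunctions $u_i\to u$, and points $P_i\to P$ at which $u_i$ and $\nabla u_i$ vanish. In particular, $c_1=0$ in (5).

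Suppose that $u_{\nu\nu}(P)>0$. In the other case the signs of all values and derivatives of $u_i$ below are reversed. By (T), $\partial_e^2u_i$ is bounded below by a positive constant in a fixed neighborhood of $P_i$. Hence $u_i>0$ on a punctured segment of the $e$-axis of fixed length. Moreover, $a=-\partial_e^2u_i(P_i)$ has a negative limit. By (6), so does $c_2$. For real $\zeta$, Lemma 1(a) and (5) give
$$u_i(F(\zeta))\le c_2\zeta^2+O(|\zeta|^{2+\sigma/2}).$$
So $u_i<0$ on a punctured arc of $\partial W$ of fixed length. Finally, (5) and Lemma 1(b) give, for large $i$,
$$\partial_\xi^2u_i(P_i)=a\varphi_{\xi\xi}(0)+2c_2\rho^{4\beta}<0,\qquad\partial_\nu^2u_i(P_i)=a\varphi_{\nu\nu}(0)-2c_2\rho^{4\beta}<0.$$
Thus $(D_i,u_i,P_i)$ is a saddle of the opposite type.

To define $\Phi_i$, fix a point $O\in D$ on the $\nu$-axis. Let $L_i$ be the rigid motion taking the coordinate frame at $P$ to the frame at $P_i$. Follow $L_i$ by the map which is linear on each ray from $L_iO$ and takes $L_iD$ onto $D_i$. Properties (a) and (b) are clear. The two axes are mapped into the segment and the arc found above, which gives (c). $\square$

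**Proof of Theorem 1.** *Step 1. Linked curves.* We claim that for every $m$ there is a saddle with $u_{\nu\nu}(P)>0$ and closed curves $\Lambda_k^\pm\subset\overline D$, $1\le k\le m$, such that
$$\pm u>0\text{ on }\Lambda_k^\pm,\qquad\operatorname{lk}(\Lambda_j^+,\Lambda_k^-)=\delta_{jk}.\tag{8}$$
Lemma 3 is the case $m=0$. Assume the claim for $m$.

By a *flip* we mean an application of Lemma 4 with large $i$, in which all curves are carried along by $\Phi_i$. A flip preserves (8). Suppose that a curve passes through $P$ once, along the $x$- or $s$-axis, and that $u$ has a strict sign on the rest of it. By Lemma 4, the same is true after a flip. The half-discs used below are so small that they miss the first $m$ pairs of curves.

Let $\Lambda^+$ be the boundary of a small half-disc centered at $P$ in the $(s,\nu)$-plane. Then $u>0$ on $\Lambda^+\setminus\{P\}$.

Make a flip, so that $u_{\nu\nu}(P)<0$. Let $\Sigma$ be a small half-disc centered at $P$ in the $(x,\nu)$-plane which meets $\Lambda^+$ only at $P$. Put $\Lambda^-=\partial\Sigma$. Then $u<0$ on $\Lambda^-\setminus\{P\}$.

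Make a second flip, carrying $\Sigma$ along. By Lemma 4(b), $\Sigma$ is still a flat half-disc near $P$. Now $u_{\nu\nu}(P)>0$. Replace a short segment of $\Lambda^+$ centered at $P$ by a semicircle in the $(s,\nu)$-plane. Then $u>0$ on all of $\Lambda^+$, and $\Lambda^+$ crosses $\Sigma$ exactly once, transversally. With suitable orientations, $\operatorname{lk}(\Lambda^+,\Lambda^-)=1$.

Make a third flip. Inside a ball which misses $\Lambda^+$, replace a short segment of $\Lambda^-$ centered at $P$ by a semicircle in the $(x,\nu)$-plane. Then $u<0$ on all of $\Lambda^-$, and the linking number is unchanged.

The new curves have linking number zero with the old ones, so (8) holds for $m+1$. A fourth flip restores $u_{\nu\nu}(P)>0$, and the claim follows.

*Step 2. Proof of (ii).* Continue Step 1 indefinitely. Make the flips so small that the domains, the eigenfunctions and each of the curves converge uniformly, and that $\min|u|$ on each completed curve stays above half of its initial value. By (C), the limit is a second eigenfunction of a symmetric convex domain, and (8) holds for all $j,k$. A slight contraction toward the origin moves each curve into the open domain.

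*Step 3. Proof of (i).* Start with $D$ and $u$ satisfying (8). This property is stable under small perturbations. Approximating $D$ by smooth $G$-invariant convex domains and using (B), we may assume that $D$ is smooth and balanced.

The only common zero of $E(\Pi)$ in $\overline\Pi$ is the origin, where no nonzero element has a critical point. So, if $\mathcal U$ was chosen small enough, there is a ball about the origin in which no nonzero element of $E(D)$ has a critical point, and outside which $E(D)$ has no common zero. By Sard's theorem, we may perturb $u$ within $E(D)$ so that $0$ is a regular value of $u$ and of $u|_{\partial D}$.

Next we split the eigenvalue. For a symmetric $3\times3$ matrix $A$, let $q_A(v)=\int_DA\nabla v\cdot\nabla v$. We claim that $A\mapsto q_A$ is a bijection onto the quadratic forms on $E(D)$. This is an open condition and the dimensions agree, so it is enough to check injectivity for $D=\Pi$.

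Suppose that $q_A=0$ on $E(\Pi)$. Testing with $\sin(\sqrt\lambda z)$ gives $A_{zz}=0$. The mixed terms give $A_{xz}=A_{yz}=0$, because $\int_QU_y=\lambda\int_QyU>0$. By the symmetry of $Q$, the remaining block vanishes provided that $\int U_x^2\ne\int U_y^2$. The test function $y$ gives $\lambda\le18/5$. Since $U$ is odd in $y$,
$$\int U_y^2\ge\frac{\pi^2}4\int U^2>\frac\lambda2\int U^2=\frac12\int(U_x^2+U_y^2).$$
This proves the claim.

Choose $A$ so that $q_A(v)/\int v^2$ is minimized on $E(D)$ only by multiples of $u$. After a change of variables, the Rayleigh quotient of the domain $(I+tA)^{-1/2}D$ is $\int_D(I+tA)\nabla v\cdot\nabla v\big/\int_Dv^2$. By first order perturbation theory, its second eigenvalue is simple for small $t>0$, and the eigenfunction tends to a multiple of $u$ in $C^1(\overline D)$. So we may assume that $\mu_2$ is simple, that the nodal set $S$ is a smooth compact surface with boundary, and that (8) holds.

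Let $D_\pm$ be the nodal domains. The Mayer–Vietoris sequence shows that $S$ is connected and that $H_1(S)\cong H_1(D_+)\oplus H_1(D_-)$. Let $\alpha_j,\beta_k\in H_1(S)$ correspond to $(\Lambda_j^+,0)$ and $(0,\Lambda_k^-)$. Up to an overall sign, the intersection form of $S$ is
$$\alpha\cdot\beta=\operatorname{lk}(\alpha^+,\beta^-)-\operatorname{lk}(\alpha^-,\beta^+),$$
where the superscripts denote cycles pushed into $D_\pm$. Hence $\alpha_j\cdot\beta_k=\delta_{jk}$ and $\alpha_j\cdot\alpha_k=0$. The form has rank at least $2m$, so $S$ has genus at least $m$.

*Step 4. Proof of (iii).* Take $D$ and $u$ from Step 3 with $m=1$, and move the two curves into the open domain. For small $\delta$, the second eigenvalue of $D\times(-\delta,\delta)^{n-3}$ is simple, with eigenfunction $u$.

Suppose that (1) holds with continuous $\psi$ and with vertical direction $(e,e')\in\mathbf R^3\times\mathbf R^{n-3}$. There are only two nodal domains, so we may assume that $u>0$ above the graph and $u<0$ below it. Then at every zero $p\in D$ of $u$, the function $t\mapsto u(p+te)$ changes sign from negative to positive. In particular $e\ne0$. Since $D$ is convex, we can never have $u(p)>0>u(p+te)$ with $t\ge0$. So $\Lambda_1^++te$ misses $\Lambda_1^-$ for all $t\ge0$, and their linking number is zero. This contradicts (8). $\square$

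A regular nodal surface in a convex domain is connected and orientable, and it meets the boundary. We expect that there are no other restrictions.

**Conjecture 1.** *Every compact connected orientable surface with nonempty boundary is homeomorphic to the nodal set of a second Neumann eigenfunction of some convex domain in $\mathbf R^3$.*

## 3. Reflecting Brownian motion and dense nodal sets

The handles in Theorem 1 are very small. In high dimensions the nodal set can also be complicated at the scale of the domain. The notation of this section is independent of Section 2.

**Theorem 2.** *For every $\varepsilon>0$ and all sufficiently large $n$, there is a smooth symmetric convex domain $D\subset\mathbf R^n$ with $B(0,1-\varepsilon)\subset D\subset B(0,1+\varepsilon)$, such that $\mu_2$ is simple and every point of $D$ lies within distance $\varepsilon$ of the nodal set.*

**Proof.** We assume that $\varepsilon<1/20$ and prove the statement with $10\varepsilon$ in place of $\varepsilon$.

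*Step 1. The domain.* Let $a=\varepsilon e^{-6/\varepsilon}/2$, and fix an odd integer $m>2\pi/\varepsilon$. For $y\in\mathbf R^2$ put $J(y)=\chi(|y|)\cos(m\arg y)$, where $\chi\ge0$ is smooth, supported in $[a/4,4a]$, and equal to $1$ on $[a/2,2a]$. Let $q$ be smooth and convex, with $q=0$ on $(-\infty,0]$, $q'>0$ on $(0,\infty)$, and $q'=1$ on $[1,\infty)$.

Write $n=d+3$ and $p=(x,z,\xi)\in\mathbf R\times\mathbf R^2\times\mathbf R^d$. Define
$$V=\frac{x^2}{2\sqrt d}+\frac{|z|^2}2-d^{1/8}xJ\Big(\frac z{\sqrt d}\Big)+\frac{q(|x|-\pi)^2}2+\sqrt d\,\big(\varepsilon q(|x|-\pi)+a\,q(|z|)\big),$$
$$H=V+|\xi|^2/2,\qquad K=\{|p|<2\sqrt d:\ H(p)<d/2\}.$$
For $|p|\le2\sqrt d$, the Hessian of the first three terms of $V$ has diagonal blocks $d^{-1/2}$ and $I+o(1)$, and off-diagonal entries $O(d^{-3/8})$. The other terms are convex. So for large $d$, $H$ is convex and even on this ball, with minimum $H(0)=0$. Uniformly for $|p|\le2$,
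$$H(\sqrt d\,p)/d=|p|^2/2+\varepsilon|x|+a|z|+o(1).$$
Hence $D=K/\sqrt d$ is smooth, symmetric and convex, and $B(0,1-3\varepsilon)\subset D\subset B(0,1+\varepsilon)$. In $K$ we have $\Delta H=d+O(\sqrt d)$ and $|\nabla H|^2\le4d$. On $\partial K$, convexity gives $p\cdot\nabla H\ge d/2$, so $|\nabla H|^2\ge d/16$.

*Step 2. The process.* Reflecting Brownian motion $p_t=(x_t,z_t,\xi_t)$ in $K$, with generator $\Delta$, satisfies
$$dp_t=\sqrt2\,dB_t-\nabla H(p_t)\,d\ell_t,$$
where $\ell$ is nondecreasing and grows only on $\partial K$. Fix $T=1+24/a$. Below, $o(1)$ denotes a quantity which tends to $0$ in probability as $d\to\infty$, uniformly in $t\le T$ and in the starting point.

Let $Y_t=1/2-H(p_t)/d\in[0,1/2]$. Itô's formula and Skorokhod's lemma give
$$\frac1d\int_0^t|\nabla H|^2\,d\ell=(t-Y_0)_++o(1).$$
Thus $\ell_{Y_0}=o(1)$, $\ell_T\le16T+o(1)$, and $\ell_t-\ell_s\ge(t-s)/4-o(1)$ for $Y_0\le s\le t$.

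We will use the following observation several times. Let $A_t=\ell_t$ on a subinterval $I$ of $[Y_0,T]$, or let $A_t=t$ on $I=[0,T]$.

**(P)** Suppose that a continuous process $Z$ satisfies
$$Z_t-Z_s\le N_t-N_s-M(A_t-A_s)$$
whenever $Z\ge0$ on $[s,t]\subset I$, where the processes $N$ are tight in $C[0,T]$ and $M\to\infty$. If $Z$ starts from $Z_*\ge0$, then it reaches $0$ before $A$ has increased by $Z_*/M+o(1)$. After any time at which $Z\le0$, we have $Z\le o(1)$.

The last assertion holds because the supremum of the right side over $s\le t$ is $o(1)$.

Apply (P) to $|x_t|-\pi-1$ with $M=\varepsilon\sqrt d/2$. Then apply it to $|x_t|-\pi-\eta$ with $M=\varepsilon q'(\eta)\sqrt d/2$, for any $\eta>0$. Treat $|z_t|$ in the same way, with $a$ in place of $\varepsilon$; its Bessel drift is at most $1/\eta$ and is included in $N$. Finally, apply (P) to $\sqrt d\,Y_t-\eta$ with $A_t=t$ and $M=3\sqrt d/4$. We obtain
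$$\begin{aligned}|x_t|&\le\pi+o(1)&&\text{when }\ell_t\ge5/\varepsilon,\\ |z_t|&=o(1)&&\text{when }\ell_t\ge5/a,\\ \sqrt d\,Y_t&=o(1)&&\text{when }t\ge1.\end{aligned}\tag{9}$$
Let $C=\{(x,0,\xi)\in\partial K:|x|\le\pi\}$. Since $|\xi_t|^2=d-2V-2dY_t$, it follows from (9) that
$$\operatorname{dist}(p_T,C)=o(1).\tag{10}$$
If $p_0$ is within $o(1)$ of $C$, then by (P) so is $p_t$ for all $t\le T$.

Suppose that $|x_t|\le\pi+o(1)$ and $J(z_t/\sqrt d)\ge0$ after a stopping time $\tau$. Let $X$ be reflecting Brownian motion in $[-\pi,\pi]$, driven by the same noise as $x$, and started at time $\tau$ from the point nearest to $x_\tau$. The first term of $V$ contributes $o(1)$ to $x$. Apart from that, $X-x$ can increase only when $X=-\pi$ or $x>\pi$, and at such times $X-x\le o(1)$. Hence
$$x_t\ge X_t-o(1),\qquad\tau\le t\le T.\tag{11}$$
If $p_0$ is within $o(1)$ of $C$, then $J$ vanishes along the path with probability tending to $1$. The argument then applies in both directions and gives $x_t=X_t+o(1)$.

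*Step 3. The eigenfunction.* The uniform distribution on $K$ is stationary. By Step 2, it concentrates near $C$, and its $x$-marginal tends to the uniform distribution on $[-\pi,\pi]$. The test function $\sin(x/2)$ gives $\mu_2(K)\le1/4+o(1)$.

Let $u$ be any eigenfunction with eigenvalue $\mu\in(0,1/2]$ and $\sup|u|=1$. Since $|\xi|^2\le d$ in $K$, a function with mean zero on the spheres in $\xi$ has Rayleigh quotient at least $(d-1)/d$. So $u$ is radial in $\xi$.

For $v=e^{-\mu t}u$, the function $v^2+2t|\nabla v|^2$ is a subsolution of the heat equation. By convexity, its outward normal derivative is nonpositive. The maximum principle at $t=1$ gives $|\nabla u|\le2$.

Thus $u|_C$ is a uniformly Lipschitz function of $x$. Along a subsequence it converges to some $\phi$, and $\mu$ converges too. Extend $\phi$ by constants outside $[-\pi,\pi]$. By (10),
$$u(p_0)=e^{\mu T}\,\mathbf E\,u(p_T)=e^{\mu T}\,\mathbf E\,\phi(x_T)+o(1)\tag{12}$$
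uniformly in $p_0$. In particular, $\phi\ne0$.

Using (12) with $p_0\in C$ and any $t\le T$ in place of $T$, we see that $\phi$ is a Neumann eigenfunction of $[-\pi,\pi]$ with eigenvalue at most $1/2$. It has mean zero, so $\phi=c\sin(x/2)$ with $c\ne0$. Orthogonality in $L^2(K)$ passes to these limits, so there cannot be two orthogonal eigenfunctions of this kind. Hence $\mu_2$ is simple for large $d$. We choose the sign of $u$ so that $c>0$. By (12), $c\ge e^{-T/4}$.

*Step 4. The sign of $u$.* Suppose that $|z_0|\ge\varepsilon\sqrt d$ and $\cos(m\arg z_0)=1$, with $x_0$ and $\xi_0$ arbitrary. Put $y_t=z_t/\sqrt d$. Until $|y_t|$ reaches $a/8$,
$$y_t=y_0-\int_0^t\Big(y+a\frac y{|y|}\Big)\,d\ell+o(1).$$
So $y_t$ stays within $o(1)$ of its initial ray, and
$$|y_t|+a=(|y_0|+a)e^{-\ell_t}+o(1).$$
Afterwards $|y_t|\le a/8+o(1)$, by (P). With probability tending to $1$, we therefore have $J(y_t)\ge0$ for all $t\le T$.

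Let $\tau'$ and $\tau$ be the first times at which $|y_t|$ equals $3a/2$ and $a$, respectively. With probability tending to $1$, we have $\tau<T$, $\ell_{\tau'}>5/\varepsilon$, and $J(y_t)\ge1/2$ on $[\tau',\tau]$. Also $\ell_\tau-\ell_{\tau'}=\log(5/4)+o(1)$.

By (9), $|x_t|\le\pi+o(1)$ after $\tau'$. Applying (P) to $\pi-x_t$ on $[\tau',\tau]$, with $M=d^{1/8}/4$, we get $x_\tau=\pi+o(1)$. Now (11) gives
$$\mathbf E\,\phi(x_T)\ge c\,\mathbf E\sin(X_T/2)-o(1)\ge c\,e^{-T/4}-o(1).$$
By (12), for large $d$ the function $u$ is positive at all such starting points. Since $H$ is even and $m$ is odd, the same argument shows that $u$ is negative wherever $|z|\ge\varepsilon\sqrt d$ and $\cos(m\arg z)=-1$.

Return to $D=K/\sqrt d$. Every $p\in D$ is within $8\varepsilon$ of a point of $B(0,1-7\varepsilon)$. By changing the $z$-coordinate of that point by at most $2\varepsilon$, we can arrange that $|z|\ge\varepsilon$ and that $\cos(m\arg z)$ takes either of the values $\pm1$. So the eigenfunction takes both signs in the convex set $D\cap\overline B(p,10\varepsilon)$, and hence it vanishes somewhere in that set. $\square$

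## REFERENCES

[1] R. Atar and K. Burdzy (2004). On Neumann eigenfunctions in lip domains. *J. Amer. Math. Soc.* **17**, 243–265.

[2] R. Atar and K. Burdzy (2026). A starlike 3-dimensional counterexample to the hot spots conjecture. arXiv:2610.19908.

[3] R. Bañuelos and K. Burdzy (1999). On the "hot spots" conjecture of J. Rauch. *J. Funct. Anal.* **164**, 1–33.

[4] K. Burdzy (2002). On nodal lines of Neumann eigenfunctions. arXiv:math/0203017.

[5] H. Chen, C. Gui and R. Yao (2023). Uniqueness of critical points of the second Neumann eigenfunctions on triangles. arXiv:2311.12659.

[6] J. de Dios Pont (2024). Convex sets can have interior hot spots. arXiv:2412.06344.

[7] A. Enciso and D. Peralta-Salas (2015). Eigenfunctions with prescribed nodal sets. *J. Differential Geom.* **101**, 197–211.

[8] P. Freitas and R. Leylekian (2026). Neumann's nodal line may be closed on doubly-connected planar domains. arXiv:2604.03169.

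[9] P. Grisvard (1985). *Elliptic Problems in Nonsmooth Domains.* Pitman, Boston.

[10] D. Jerison (2000). Locating the first nodal line in the Neumann problem. *Trans. Amer. Math. Soc.* **352**, 2301–2317.

[11] D. Jerison (2019). The two hyperplane conjecture. *Acta Math. Sin. (Engl. Ser.)* **35**, 728–748. Numbering as in arXiv:1809.10759.

[12] D. Jerison and N. Nadirashvili (2000). The "hot spots" conjecture for domains with two axes of symmetry. *J. Amer. Math. Soc.* **13**, 741–772.

[13] C. Judge and S. Mondal (2020). Euclidean triangles have no hot spots. *Ann. of Math.* **191**, 167–211. Erratum (2022), **195**, 337–362.

[14] OpenAI (2026). Strict hot spots and absence of interior critical points on smooth simply connected planar domains. Preprint, September 24, 2026, github.com/openai/math.

[15] G. Pólya (1952). Remarks on the foregoing paper. *J. Math. and Phys.* **31**, 55–57.
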